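\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\Db}{D^b_{\mathrm{coh}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\At}{At}
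\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}

\title{Logarithmic Kodaira dimension is a Fourier--Mukai invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that derived equivalent smooth quasi-projective varieties in characteristic zero have isomorphic logarithmic canonical rings. In particular, they have the same logarithmic Kodaira dimension. The result extends to the smooth loci of normal varieties, and being of Calabi--Yau type is a derived invariant as well. In positive characteristic, the same method shows that Frobenius splitting is a derived invariant of normal quasi-projective varieties, with no Gorenstein or properness hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

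Varieties are classified, to a first approximation, by their pluricanonical forms. For a variety which is not proper, the relevant forms are those singled out by Iitaka \cite{Iit77}. Let $X$ be a smooth quasi-projective variety in characteristic zero. Choose a smooth projective compactification $\overline X$ whose boundary $D$ has simple normal crossings. The \textit{logarithmic canonical ring}
\[
\overline R(X)=\bigoplus_{m\geq0}H^0\bigl(\overline X,\cO(m(K_{\overline X}+D))\bigr)
\]
does not depend on this choice. The dimensions of its graded pieces are the logarithmic plurigenera, and their rate of growth is the logarithmic Kodaira dimension $\overline\kappa(X)$.

\begin{question}\label{q:main}
Is $\overline\kappa(X)$ determined by the derived category of $X$?
\end{question}

Fix an algebraically closed field $k$. Throughout, a \textit{variety} is an integral quasi-projective $k$-scheme. Varieties $X$ and $Y$ are \textit{Fourier--Mukai partners} if there is an $E\in\Dqc(X\times Y)$ whose integral transform $\Phi_E\colon\Dqc(X)\to\Dqc(Y)$ is an equivalence. See \S\ref{sec:transforms}. This holds whenever the bounded derived categories are equivalent, see Corollary~\ref{cor:exact}.

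\subsection{Background}

For smooth projective varieties, the answer to Question~\ref{q:main} is yes. Indeed, Orlov showed that the canonical ring can be recovered from the Serre functor. See \cite{Orl03} and \cite[Proposition 6.1]{Huy06}.

Without properness, this argument leads to the ring $\bigoplus_m H^0(X,\omega_X^m)$, whose size says little about $\overline\kappa(X)$. For example, the complements of one, two, and three points in $\mathbb P^1$ all have trivial canonical bundle, while their logarithmic Kodaira dimensions are $-\infty$, $0$, and $1$. The subring $\overline R(X)$ is cut out by conditions along a boundary which does not meet $X$. An equivalence comes with no extension to this boundary. It also need not induce a birational map, as dual abelian schemes show. Hence, the poles of a form have to be controlled from the interior.

There is a parallel problem in characteristic $p$. A Frobenius splitting is a section of $\omega_X^{1-p}$ which satisfies a condition involving the Cartier operator. Patakfalvi asked whether the existence of a splitting is a derived invariant \cite[Remark 12.21]{KV23}. Matsumoto recently gave a positive answer for smooth projective varieties and in the Gorenstein setting \cite{Mat26}.

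\subsection{Results}

We answer Question~\ref{q:main}, and allow normal singularities.

\begin{theorem}\label{thm:main}
Assume $\operatorname{char}k=0$. If normal varieties $X$ and $Y$ are Fourier--Mukai partners, then there is an isomorphism of graded $k$-algebras
\[
\overline R(X_\reg)\cong\overline R(Y_\reg).
\]
In particular, $X_\reg$ and $Y_\reg$ have the same logarithmic plurigenera and the same logarithmic Kodaira dimension.
\end{theorem}

The proof also applies to anticanonical forms. A normal projective variety $X$ is of \textit{Calabi--Yau type} (resp.\ \textit{klt Calabi--Yau type}) if there is an effective $\mathbb Q$-divisor $\Delta$ such that $K_X+\Delta\sim_{\mathbb Q}0$ and $(X,\Delta)$ is log canonical (resp.\ klt).

\begin{theorem}\label{thm:cy}
Assume $\operatorname{char}k=0$, and let $X$ and $Y$ be normal Fourier--Mukai partners.
\begin{enumerate}
\item Smooth projective models of $X$ and $Y$ have the same geometric genus.
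\item Suppose $X$ and $Y$ are projective. Then $X$ is of Calabi--Yau type if, and only if, $Y$ is. The same holds for klt Calabi--Yau type and for Fano type.
\end{enumerate}
\end{theorem}

In positive characteristic, we answer Patakfalvi's question for all normal varieties.

\begin{theorem}\label{thm:fsplit}
Assume $\operatorname{char}k=p>0$, and let $X$ and $Y$ be normal Fourier--Mukai partners. Then $X$ is Frobenius split if, and only if, $Y$ is Frobenius split.
\end{theorem}

These three theorems are proved in \S\ref{sec:invariants}.

\begin{corollary}\label{cor:exact}
Let $X$ and $Y$ be normal varieties admitting an exact $k$-linear equivalence $\Db(X)\cong\Db(Y)$. Then $X$ and $Y$ are Fourier--Mukai partners, and so the theorems above apply to them.
\end{corollary}

\begin{proof}
An object $K\in\Db(X)$ is perfect exactly when, for each $H\in\Db(X)$, only finitely many groups $\Ext^i(K,H)$ are nonzero. Hence, the equivalence restricts to $\Perf(X)\cong\Perf(Y)$. The category of perfect complexes on a quasi-projective scheme has a unique dg enhancement \cite{LO10}. Thus, the standard enhancements are quasi-equivalent, and so are their module categories $\Dqc(X)$ and $\Dqc(Y)$. Such an equivalence has a kernel by \cite[Theorem 8.9]{Toe07}.
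\end{proof}

\subsection{Comparisons}

To our knowledge, Theorem~\ref{thm:main} is new even for smooth varieties, and the assertion on Calabi--Yau type is new even for smooth projective varieties. The closest earlier results are these.
\begin{itemize}
\item Canonical divisors of smooth projective partners are compared in \cite{Orl03,Kaw02}, and those of Gorenstein projective partners in \cite{HLS09}. Proposition~\ref{prop:ring} extends Orlov's argument to our setting, but gives no information on poles.
\item For proper partners, Gorensteinness is invariant by \cite{GL26}. Krull dimension and the depths at closed points are invariant by \cite{Lan26}.
\item Mixed Hodge numbers of singular projective partners of small dimension are studied in \cite{Kon26}.
\item Krah and Vial show that Frobenius splitting is invariant for normal Gorenstein projective varieties with big anticanonical divisor \cite[Remark 12.21]{KV23}. The Artin--Mazur height of a Calabi--Yau variety is invariant by \cite{AB22}.
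\item Matsumoto proves invariance of the quasi-$F$-split height, for smooth projective varieties and for singular Gorenstein schemes \cite[Theorem B]{Mat26}. Height one is Frobenius splitting, so Theorem~\ref{thm:fsplit} is due to Matsumoto in the cases treated there. What we add is that neither a Gorenstein nor a properness hypothesis is needed. We do not treat higher heights.
\item The symplectic counterpart of Question~\ref{q:main} is studied in \cite{McL14}.
\end{itemize}

We do not prove that the higher plurigenera of a smooth projective model are invariant. See Remark~\ref{rmk:limit}.

\subsection{Methodology}

\subsubsection{Key step}

Let $n=\dim X$, and write $R(X)=\bigoplus_{m\in\mathbb Z}H^0(X,\cO(mK_X))$. A partnership gives an isomorphism $\rho\colon R(X)\to R(Y)$, once we choose an identification of the two twists of the kernel by canonical bundles. We show that, for a suitable choice, $\rho$ is computed by an integral formula.

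Suppose $s$ has degree $m$ and $t=\rho(s)$. On \'etale covers $T$ and $W$ of open subsets of $X$ and $Y$, write $s=\sigma^m$ and $t=\tau^m$ for $n$-forms $\sigma$ and $\tau$. The pullback of the kernel to $T\times W$ splits into eigenobjects $G_\zeta$, indexed by the $m$-th roots of unity, and
\begin{equation}\label{eq:intro}
|m|\,\sigma=\sum_{\zeta^m=1}\zeta\,\gamma(G_\zeta,\tau).
\end{equation}
Here $\gamma(G,\tau)$ is the $n$-form on $T$ obtained by multiplying $n$ Kodaira--Spencer classes of $G$, taking the trace, and integrating against $\tau$. See Proposition~\ref{prop:identity}. Forms of this kind go back to Mukai \cite{Muk84}; see also \cite{KM09}.

\subsubsection{Argument overview}

In \S\ref{sec:rings}, we show that the support of the kernel is proper over both factors and matches the Gorenstein loci. For the latter, we compare the two dualizing complexes at a point of the support. This technique is taken from Lank \cite{Lan26}, who compares their top cohomological degrees in the proper case.

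After \eqref{eq:intro} is established in \S\ref{sec:families}, the equivalence plays no further role. It remains to see which properties of $\tau$ pass to $\gamma(G,\tau)$. In characteristic zero, we show that $\gamma(G,\tau)$ is a combination of traces of $\tau$ along algebraic correspondences, that is, of induced differentials in the sense of Mumford \cite{Mum69}. Pullbacks and traces preserve logarithmic poles. To reach this description, we double $W$ along its boundary and move cycles off the singular locus, as in \cite{LW85}. See \S\ref{sec:poles}.

In characteristic $p$, we show that $\gamma(G,\tau)$ is fixed by the Cartier operator whenever $\tau$ is. This uses topological restriction homology, in the manner of Antieau and Bragg \cite{AB22}. See \S\ref{sec:cartier}.

\section{Preliminaries}

\subsection{Notation}

Schemes are quasi-projective over $k$, and points are closed. The skyscraper sheaf at $x$ is $\cO_x$. Pullbacks, pushforwards, tensor products, and $\sHom$ of complexes are derived. Projections from a product are denoted $\pi_X$, $\pi_Y$, and so on. For a closed subset $Z\subseteq W$, we write $\Perf_Z(W)$ for the perfect complexes supported on $Z$.

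For $M\in D^-_{\mathrm{coh}}(W)$ and a point $z\in W$, put
\[
P_z(M)=\sum_i\dim_kH^{-i}(M\otimes\cO_z)\,u^i\in\mathbb Z((u)).
\]
Then $P_z(M\otimes N)=P_z(M)P_z(N)$. By Nakayama's lemma, $P_z(M)\neq0$ if, and only if, $z\in\Supp M$.

\subsection{Duality}\label{sec:duality}

We use Grothendieck duality as in \cite{Har66}. Let $W$ have pure dimension $n$. Denote by $\omega_W^\bullet$ its dualizing complex, and set $\omega_W=\mathcal H^{-n}(\omega_W^\bullet)$. For a closed subset $Z\subseteq W$ which is proper over $k$, there is a trace
\[
\int_W\colon H^n_Z(W,\omega_W)\to k.
\]
It is compatible with open immersions and with the trace maps of finite morphisms. If $W$ is Gorenstein and $K\in\Perf_Z(W)$, then Serre duality says that
\begin{equation}\label{eq:serre}
\Hom(K,K)\times\Ext^n(K,K\otimes\omega_W)\to k,\qquad(f,\xi)\mapsto\int_W\tr(\xi f)
\end{equation}
is a perfect pairing.

In characteristic $p$, write $\Fr$ for the absolute Frobenius. Its trace is the \textit{Cartier operator} $C\colon\Fr_*\omega_W\to\omega_W$, which commutes with \'etale pullback. For $\tau\in H^0(W,\omega_W)$ and $\eta\in H^n_Z(W,\cO_W)$, compatibility of traces gives
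\begin{equation}\label{eq:cartier}
\int_W\tau\cdot\Fr(\eta)=\Bigl(\int_WC(\tau)\cdot\eta\Bigr)^p.
\end{equation}

\subsection{Integral transforms}\label{sec:transforms}

For $E\in\Dqc(X\times Y)$, set $\Phi_E=\pi_{Y*}(\pi_X^*(-)\otimes E)$. By \cite[Theorem 8.9]{Toe07}, kernels up to isomorphism correspond bijectively to coproduct preserving dg functors $\Dqc(X)\to\Dqc(Y)$ up to isomorphism. Equivalently, $E$ is determined by the dg bimodule
\[
(K,H)\mapsto\mathrm R\Gamma(X\times Y,\,E\otimes\pi_X^*K\otimes\pi_Y^*H),\qquad K\in\Perf(X),\ H\in\Perf(Y).
\]

Suppose $\Phi_E$ is an equivalence. Then its inverse has a kernel $E'\in\Dqc(X\times Y)$, and both convolutions of $E$ with $E'$ are structure sheaves of diagonals. Two consequences will be used. First, $E$ and $E'$ remain inverse kernels when each is read in the opposite direction, so the situation is symmetric in $X$ and $Y$. Second, $E$ induces an equivalence $\Dqc(X\times X)\to\Dqc(X\times Y)$. This equivalence sends $\cO_\Delta$ to $E$ and commutes with tensoring by objects from the first factor.

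\subsection{Logarithmic forms}

In this subsection, $\operatorname{char}k=0$. Let $L/k$ be a finitely generated field of transcendence degree $n$. A \textit{form of weight $m\neq0$} is an element of $(\Omega^n_{L/k})^{\otimes m}$.

\begin{definition}
Let $s$ be a nonzero form of weight $m$. For a prime divisor $D$ on a normal model of $L$, put
\[
A_s(D)=1+\ord_D(s)/m.
\]
We call $s$ \textit{logarithmic} if $A_s(D)\geq0$ for all $D$, and \textit{integrable} if $A_s(D)>0$ for all $D$. By convention, zero has both properties. On a reduced scheme with several components, the condition is imposed on each component.
\end{definition}

\begin{lemma}\label{lem:log}
The following hold, and \textup{(1)} and \textup{(2)} also hold for integrable forms.
\begin{enumerate}
\item A form is logarithmic if, and only if, a nonzero tensor power of it is. It is logarithmic if, and only if, its pullback to a finite extension of $L$ is.
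\item Logarithmic forms of weight one form a vector space, and they are preserved by the trace of a finite extension.
\item If $X$ is a smooth variety and $m\geq1$, then $\overline R(X)_m$ is the set of logarithmic elements of $H^0(X,\omega_X^m)$. The integrable forms of weight one are the regular $n$-forms on a smooth projective model.
\item Let $X$ be normal and projective, $m\geq1$, and $0\neq s\in R(X)_{-m}$. Then the pair $(X,\operatorname{div}(s)/m)$ is log canonical (resp.\ klt) if, and only if, $s$ is logarithmic (resp.\ integrable).
\end{enumerate}
\end{lemma}

\begin{proof}
Taking a tensor power does not change $A_s$. If $D'$ lies over $D$ in a finite extension with ramification index $e$, then the Hurwitz formula gives $A_s(D')=eA_s(D)$. This proves (1).

In weight one, the two conditions say that all poles are simple, or that there are no poles. These conditions are linear. In a Galois closure, a trace is a sum of conjugates, so (2) follows from (1).

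For (3), the inequality $A_s(D)\geq0$ says that the pole along $D$ has order at most $m$. Thus, a logarithmic element of $H^0(X,\omega_X^m)$ lies in $\overline R(X)_m$. The converse holds because a simple normal crossings pair is log canonical. The last claim holds because regular forms pull back to regular forms.

For (4), note that $A_s(D)$ is the log discrepancy of the pair along $D$.
\end{proof}

\section{Canonical rings}\label{sec:rings}

In this section, $X$ and $Y$ are normal varieties, and $E$ gives a Fourier--Mukai partnership with inverse kernel $E'$. Put $\Sigma=\Supp E$.

\begin{lemma}\label{lem:proper}
The kernel $E$ belongs to $\Db(X\times Y)$, and $\Sigma$ is proper and surjective over both $X$ and $Y$. Moreover, $E$ is perfect on $X_\reg\times Y$.
\end{lemma}

\begin{proof}
Choose a projective compactification $j\colon X\to\overline X$ whose boundary is a Cartier divisor. The transform with kernel $\overline E=(j\times1)_*E$ is $\Phi_E\circ j^*$. Since an equivalence preserves compact objects, it sends $\Perf(\overline X)$ into $\Perf(Y)$. For $\overline X$ proper, a kernel whose transform sends $\Perf(\overline X)$ into $\Db(Y)$ lies in $\Db(\overline X\times Y)$ \cite[Theorem 1.1.3]{BNP17}. Hence, $\overline E$ and $E$ are bounded and coherent.

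A local equation of the boundary acts invertibly on the cohomology sheaves of $\overline E$. By Nakayama's lemma, these sheaves vanish along the boundary. Thus, $\Sigma$ is closed in $\overline X\times Y$, and so it is proper over $Y$. It surjects onto $X$ because $E|_{\{x\}\times Y}=\Phi_E(\cO_x)$ is nonzero for every $x$. The other two assertions on $\Sigma$ follow by symmetry.

If $x\in X_\reg$, then $\cO_x$ is perfect, and hence, so is $\Phi_E(\cO_x)$. Thus, the derived fiber of $E$ at every point $(x,y)$ is bounded. This proves the last claim.
\end{proof}

\begin{lemma}\label{lem:twists}
There is an isomorphism
\begin{equation}\label{eq:twists}
E\otimes\pi_X^*\omega_X^\bullet\cong E\otimes\pi_Y^*\omega_Y^\bullet.
\end{equation}
Moreover, $\Supp E'=\Sigma$.
\end{lemma}

\begin{proof}
Let $K\in\Perf(X)$ and $H\in\Perf(Y)$. Then $\pi_Y^!H=\pi_X^*\omega_X^\bullet\otimes\pi_Y^*H$. Since $\Sigma$ is proper over $Y$, duality for $\pi_Y$ applies to $E\otimes\pi_X^*K$. This gives
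\[
\begin{aligned}
\mathrm R\Gamma\bigl(\sHom(E,\pi_X^*\omega_X^\bullet)\otimes\pi_X^*K^\vee\otimes\pi_Y^*H\bigr)
&\cong\RHom(E\otimes\pi_X^*K,\pi_Y^!H)\\
&\cong\RHom_Y(\Phi_EK,H)\\
&\cong\RHom_X(K,\Phi_E^{-1}H)\\
&\cong\mathrm R\Gamma\bigl(E'\otimes\pi_X^*K^\vee\otimes\pi_Y^*H\bigr).
\end{aligned}
\]
These are isomorphisms of dg bimodules. Hence, $E'\cong\sHom(E,\pi_X^*\omega_X^\bullet)$ by \S\ref{sec:transforms}. By symmetry, $E'\cong\sHom(E,\pi_Y^*\omega_Y^\bullet)$.

Let $\mathbb D=\sHom(-,\omega^\bullet_{X\times Y})$, which is an involution on complexes with coherent cohomology. Since $\omega^\bullet_{X\times Y}=\pi_X^*\omega_X^\bullet\otimes\pi_Y^*\omega_Y^\bullet$, we have $\mathbb D(\pi_Y^*\omega_Y^\bullet)=\pi_X^*\omega_X^\bullet$, and likewise with the factors exchanged. Thus, the two formulas for $E'$ read
\[
\mathbb D(E\otimes\pi_Y^*\omega_Y^\bullet)\cong E'\cong\mathbb D(E\otimes\pi_X^*\omega_X^\bullet).
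\]
Applying $\mathbb D$ gives \eqref{eq:twists}. The claim on supports follows because $\mathbb D$ preserves supports and dualizing complexes have full support.
\end{proof}

Denote by $U\subseteq X$ and $V\subseteq Y$ the Gorenstein loci. They are open and contain the smooth loci. By normality, $R(X)_m=H^0(U,\omega_U^m)$ and $R(Y)_m=H^0(V,\omega_V^m)$.

\begin{lemma}[cf.\ \cite{Lan26}]\label{lem:gorenstein}
We have $\dim X=\dim Y$ and $\Sigma\cap(U\times Y)=\Sigma\cap(X\times V)$. The restriction of $E$ to $U\times V$ gives a Fourier--Mukai partnership between $U$ and $V$.
\end{lemma}

\begin{proof}
Let $z=(x,y)\in\Sigma$. By \eqref{eq:twists},
\[
P_z(E)\,P_x(\omega_X^\bullet)=P_z(E)\,P_y(\omega_Y^\bullet).
\]
Since $P_z(E)\neq0$ and $\mathbb Z((u))$ is a domain, $P_x(\omega_X^\bullet)=P_y(\omega_Y^\bullet)$. Now $x\in U$ if, and only if, $P_x(\omega_X^\bullet)$ is a power of $u$, and then the exponent is $\dim X$. The same holds for $Y$. As $\Sigma$ meets $U\times Y$, the first two claims follow.

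The kernels $E$ and $E'$ are both supported on $\Sigma$. Hence, their convolutions commute with restriction to $U$ and $V$, and so the restricted kernels are still inverse to each other.
\end{proof}

From now on, $n=\dim X$, and $E$ denotes the restriction to $U\times V$. By \eqref{eq:twists}, we may choose an isomorphism
\begin{equation}\label{eq:phi}
\varphi\colon E\to E\otimes\Lambda,\qquad\Lambda=\pi_V^*\omega_V\otimes\pi_U^*\omega_U^{-1}.
\end{equation}
It has powers $\varphi^m\colon E\to E\otimes\Lambda^m$ for all $m\in\mathbb Z$. We regard a section of a line bundle as acting on $E$ by multiplication. Such multiplications commute with all morphisms.

\begin{proposition}\label{prop:ring}
For each $s\in R(X)_m$, there is a unique $t\in R(Y)_m$ such that
\begin{equation}\label{eq:rho}
\varphi^m\circ s=t\colon E\to E\otimes\pi_V^*\omega_V^m.
\end{equation}
The map $\rho\colon s\mapsto t$ is an isomorphism of graded $k$-algebras $R(X)\to R(Y)$. If $(x,y)\in\Sigma\cap(U\times V)$, then $s(x)\neq0$ if, and only if, $t(y)\neq0$.
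\end{proposition}

\begin{proof}
The equivalence $\Dqc(U\times U)\to\Dqc(U\times V)$ induced by $E$ gives a bijection
\[
H^0(U,\omega_U^m)=\Hom(\cO_\Delta,\cO_\Delta\otimes\pi_1^*\omega_U^m)\to\Hom(E,E\otimes\pi_U^*\omega_U^m).
\]
It sends $s$ to multiplication by $s$. The same holds for $V$, and $\varphi^m$ identifies the two targets. Hence, $\rho$ is well defined and bijective. It is multiplicative because multiplications commute with $\varphi$. For the last claim, restrict \eqref{eq:rho} to the derived fiber of $E$ at $(x,y)$, which is nonzero.
\end{proof}

\section{Forms from families}\label{sec:families}

Let $T$ be smooth, and let $W$ be reduced and Gorenstein, both of pure dimension $n$. A \textit{family} is a perfect complex $G$ on $T\times W$ whose support is proper over $T$. For $x\in T$, the complex $G_x=\Phi_G(\cO_x)$ is perfect with proper support. Recall that $\Ext^*_T(\cO_x,\cO_x)$ is the exterior algebra on the tangent space $\Ext^1_T(\cO_x,\cO_x)$.

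\begin{definition}\label{def:gamma}
Let $G$ be a family and $\theta\colon G\to G\otimes\pi_W^*\omega_W$ a morphism. For tangent vectors $v_1,\dots,v_n$ at $x\in T$, put
\[
\gamma(G,\theta)(v_1,\dots,v_n)=\int_W\tr\bigl(\theta_x\circ\Phi_G(v_1\cdots v_n)\bigr).
\]
If $\theta$ is multiplication by $\tau\in H^0(W,\omega_W)$, we write $\gamma(G,\tau)$.
\end{definition}

\begin{lemma}\label{lem:gamma}
This defines a regular $n$-form $\gamma(G,\theta)$ on $T$, with the following properties.
\begin{enumerate}
\item It is $\cO(T)$-linear in $\theta$ and additive for direct sums of pairs $(G,\theta)$.
\item It commutes with \'etale base change on $T$. Pulling back along a finite \'etale cover of $W$ of degree $d$ multiplies it by $d$.
\item If $g\colon T\to\mathbb A^n$ is finite and generically \'etale, then
\[
\gamma\bigl((g\times1)_*G,(g\times1)_*\theta\bigr)=\tr_g\gamma(G,\theta).
\]
\end{enumerate}
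\end{lemma}

\begin{proof}
To prove regularity, assume $T$ is affine with coordinate vector fields $\partial_1,\dots,\partial_n$. Let $\At(G)\colon G\to G\otimes\Omega^1_{T\times W}[1]$ be the Atiyah class \cite{BF03}. Denote its contraction with $\partial_i$ by $\kappa_i\in\Ext^1(G,G)$. The restriction of $\kappa_i$ to $\{x\}\times W$ is the Kodaira--Spencer class in the direction $\partial_i$. Up to a universal sign, this is $\Phi_G(\partial_i|_x)$; see \cite[Lemma 4.4]{Bri99} and \cite{KM09}.

Let $\overline W$ be a projective compactification of $W$. The support of $G$ is closed in $T\times\overline W$. Hence, $\gamma(G,\theta)(\partial_1,\dots,\partial_n)$ is, up to sign, the image of $\tr(\theta\kappa_1\cdots\kappa_n)$ under
\[
H^n_{\Supp G}(T\times W,\pi_W^*\omega_W)\to\cO(T)\otimes_kH^n(\overline W,\omega_{\overline W})\to\cO(T).
\]
Thus, it is a regular function.

Properties (1) and (2) follow from the definition and the compatibilities of $\int_W$. In (3), the morphism $g$ is finite and flat, so $(g\times1)_*G$ is a family. Both sides are regular forms, so we may compare them at a point over which $g$ is \'etale. There, the fiber of $(g\times1)_*G$ is the direct sum of the $G_x$ for $x$ in the preimage, and both sides are the corresponding sum.
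\end{proof}

We return to the partnership of \S\ref{sec:rings}. By Lemmas~\ref{lem:proper} and~\ref{lem:gorenstein}, the restriction of $E$ to $X_\reg\times V$ is a family. A local section $\sigma$ of $\omega_{X_\reg}$ gives a morphism $\varphi\circ\sigma\colon E\to E\otimes\pi_V^*\omega_V$ over its domain.

\begin{lemma}\label{lem:normalize}
The isomorphism $\varphi$ in \eqref{eq:phi} can be chosen so that $\gamma(E,\varphi\circ\sigma)=\sigma$ for every local section $\sigma$ of $\omega_{X_\reg}$.
\end{lemma}

\begin{proof}
Start with any $\varphi$. The map $\sigma\mapsto\gamma(E,\varphi\circ\sigma)$ is an endomorphism of the line bundle $\omega_{X_\reg}$. Hence, it is multiplication by some $c\in\cO(X_\reg)$.

Let $x\in X_\reg$. Choose $\sigma$ with $\sigma(x)\neq0$ and a basis $v_1,\dots,v_n$ of the tangent space. Since $\Phi_E$ is fully faithful, $\Phi_E(v_1\cdots v_n)$ is nonzero and $\Hom(E_x,E_x)=k$. Since $(\varphi\circ\sigma)_x$ is an isomorphism, its composite with $\Phi_E(v_1\cdots v_n)$ is a nonzero element of $\Ext^n(E_x,E_x\otimes\omega_V)$. By \eqref{eq:serre}, this element pairs nontrivially with the identity. Thus, $c(x)\neq0$.

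By normality, $c$ and $c^{-1}$ extend to $X$. Replace $\varphi$ with $c^{-1}\varphi$.
\end{proof}

Fix such a $\varphi$, and let $\rho$ be the associated isomorphism of Proposition~\ref{prop:ring}. Let $m$ be an integer which is nonzero in $k$. Take $0\neq s\in R(X)_m$ and put $t=\rho(s)$. Denote by $X_s\subseteq X_\reg$ and $V_t\subseteq V$ the open subsets where $s$ and $t$ do not vanish. Let
\[
T\to X_s,\qquad W\to V_t
\]
be the finite \'etale covers of degree $|m|$ parametrizing the $m$-th roots of $s$ in $\omega_{X_s}$ and of $t$ in $\omega_{V_t}$. They may be disconnected. They carry tautological generators $\sigma$ of $\omega_T$ and $\tau$ of $\omega_W$, with $\sigma^m=s$ and $\tau^m=t$.

\begin{proposition}\label{prop:identity}
There are families $G_\zeta$ on $T\times W$, indexed by the $\zeta\in k$ with $\zeta^m=1$, such that
\[
|m|\,\sigma=\sum_\zeta\zeta\,\gamma(G_\zeta,\tau).
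\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gorenstein} and Proposition~\ref{prop:ring}, the part of $\Sigma$ over $X_s$ lies in $X_s\times V_t$. Hence, the pullback $G$ of $E$ to $T\times W$ is a family. Lemmas~\ref{lem:normalize} and~\ref{lem:gamma} give
\[
\gamma(G,\varphi\circ\sigma)=|m|\,\sigma.
\]
Since $\tau$ generates $\omega_W$, we can write $\varphi\circ\sigma=\tau\circ\alpha$ for an automorphism $\alpha$ of $G$. Taking $m$-th powers and using \eqref{eq:rho}, we find $\alpha^m=1$.

The polynomial $u^{|m|}-1$ has distinct roots in $k$, and idempotents split in the derived category. Thus, $G=\bigoplus_\zeta G_\zeta$, where $\alpha$ acts on $G_\zeta$ by $\zeta$. Each $G_\zeta$ is a family, and Lemma~\ref{lem:gamma}(1) finishes the proof.
\end{proof}

\section{Poles}\label{sec:poles}

In this section, $\operatorname{char}k=0$. Let $T$ and $W$ be as at the start of \S\ref{sec:families}.

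\begin{proposition}\label{prop:poles}
Let $G$ be a family on $T\times W$, and let $\tau\in H^0(W,\omega_W)$. If $\tau$ is logarithmic (resp.\ integrable), then so is $\gamma(G,\tau)$.
\end{proposition}

\begin{proof}
The conclusion depends only on the generic points of $T$. Hence, we may assume $T$ is affine and connected, and shrink it at will.

\textit{Step 1: we pass to a projective scheme.}
Choose a reduced projective scheme $\overline W$ containing $W$ as a dense open subset. There is a coherent ideal $I\subseteq\cO_{\overline W}$, whose zero set is $\overline W\setminus W$, such that $\tau$ extends to a homomorphism $\overline\tau\colon I\to\omega_{\overline W}$. Indeed, a sufficiently high power of the ideal of the boundary works. Let $\nu\colon Q\to\overline W$ be the finite morphism with
\[
\nu_*\cO_Q=\{(a,b)\in\cO_{\overline W}\times\cO_{\overline W}:a-b\in I\}.
\]
Then $Q$ is reduced and projective, and contains $W\sqcup W$ as a dense open subset. By duality for $\nu$, the homomorphism $(a,b)\mapsto\overline\tau(a-b)$ is a section $\lambda\in H^0(Q,\omega_Q)$. It restricts to $\tau$ on the first copy of $W$ and to $-\tau$ on the second.

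Place $G$ on the first copy. Its support is closed in $T\times Q$, so it extends by zero to a perfect complex on $T\times Q$.

\textit{Step 2: we express $\gamma(G,\tau)$ by a Chern character.}
Denote by $c\mapsto\langle c\rangle$ the composite
\[
H^n(T\times Q,\Omega^n_{T\times Q})\to H^0(T,\Omega^n_T)\otimes_kH^n(Q,\cO_Q)\to H^0(T,\Omega^n_T).
\]
The first map is induced by the projection $\Omega^n_{T\times Q}\to\pi_T^*\Omega^n_T$, and the second by $\eta\mapsto\int_Q\lambda\cdot\eta$. Put $\ch_n(G)=\tr(\At(G)^n)/n!$. This class is additive in distinguished triangles and commutes with pullback \cite{BF03}.

Contracting $\At(G)^n$ with $\partial_1\wedge\dots\wedge\partial_n$ gives a signed sum of the $n!$ products of the classes $\kappa_i$ from the proof of Lemma~\ref{lem:gamma}. On each fiber over $T$, these classes anticommute, since they come from an exterior algebra. Hence,
\[
\gamma(G,\tau)=\pm\langle\ch_n(G)\rangle.
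\]

\textit{Step 3: we reduce to cycles.}
Since $T\times Q$ is quasi-projective, $G$ is represented by a bounded complex of vector bundles. Each of these is a globally generated bundle tensored with a negative power of a very ample line bundle on $Q$. Hence, each is pulled back along some morphism $f\colon T\times Q\to B$, where $B$ is the product of a Grassmannian and a projective space.

The space $H^n(B,\Omega^n_B)$ is spanned by the classes $\cl(S)$ of the Schubert varieties of codimension $n$. This remains true after translating all of them by a general element of the product of general linear groups acting transitively on $B$. By Lemma~\ref{lem:log}(2), it is enough to prove that $\langle f^*\cl(S)\rangle$ is logarithmic (resp.\ integrable) for a general translate $S$.

Put $Q^\circ=W_\reg\sqcup W_\reg$ and $\Gamma=f^{-1}(S)$. Kleiman's theorem says that the preimage of a general translate has the expected dimension, and that it is smooth if the source and the subvariety are smooth \cite[Theorem 2]{Kle74}. Thus, both $f^{-1}(S\setminus S_\reg)$ and $\Gamma\cap(T\times(Q\setminus Q^\circ))$ have dimension less than $n$. Away from them, $\Gamma$ is smooth of dimension $n$. After shrinking $T$, we may therefore assume that
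\begin{itemize}
\item $\Gamma\subseteq T\times Q^\circ$ and $f(\Gamma)\subseteq S_\reg$;
\item $\Gamma$ is finite and \'etale over $T$ (possibly empty).
\end{itemize}

\textit{Step 4: we compute.}
The class $\cl(S)$ comes from $H^n_S(B,\Omega^n_B)$. Along $S_\reg$, it is the symbol
\[
\Bigl[\frac{dz_1\wedge\dots\wedge dz_n}{z_1\cdots z_n}\Bigr],
\]
where $z_1,\dots,z_n$ are local equations of $S$. These pull back to local equations of $\Gamma$. Hence, $f^*\cl(S)$ is the image of the class of $\Gamma$ in $H^n_\Gamma(T\times Q,\Omega^n_{T\times Q})$.

\'Etale locally on $T$, the scheme $\Gamma$ is a disjoint union of graphs of morphisms $h\colon T\to Q^\circ$. Choose local coordinates $w_i$ on $Q^\circ$, and write $h_i=h^*w_i$ and $\lambda=\ell\,dw_1\wedge\dots\wedge dw_n$. Near the graph of $h$, the projection of the symbol to $\pi_T^*\Omega^n_T$ is
\[
\pm\Bigl[\frac{dh_1\wedge\dots\wedge dh_n}{(w_1-h_1)\cdots(w_n-h_n)}\Bigr].
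\]
Its residue against $\lambda$ is $\pm(h^*\ell)\,dh_1\wedge\dots\wedge dh_n=\pm h^*\lambda$, with a sign depending only on $n$. Summing over the graphs gives
\[
\langle f^*\cl(S)\rangle=\pm\tr_{\Gamma/T}\bigl(\pi_Q^*\lambda|_\Gamma\bigr).
\]

Consider a component of $\Gamma$. If it dominates no component of $Q^\circ$, then the $n$-form $\lambda$ pulls back to zero on it. Otherwise, it is generically finite over a component of $W$, and $\lambda$ pulls back to the pullback of $\pm\tau$. In both cases, Lemma~\ref{lem:log}(1) and (2) show that its contribution is logarithmic (resp.\ integrable).
\end{proof}

\section{The Cartier operator}\label{sec:cartier}

In this section, $\operatorname{char}k=p>0$. Let $T$ and $W$ be as at the start of \S\ref{sec:families}. The first lemma is a version with supports of an argument from \cite{AB22}.

\begin{lemma}\label{lem:TR}
Let $Z\subseteq T$ and $Z'\subseteq W$ be closed, and let $\Psi\colon\Perf_Z(T)\to\Perf_{Z'}(W)$ be a dg functor. There is an additive map
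\[
\beta\colon H^n_Z(T,\cO_T)\to H^n_{Z'}(W,\cO_W)
\]
which commutes with $\Fr$ and satisfies $\beta(\tr\xi)=\tr\Psi(\xi)$ for all $K\in\Perf_Z(T)$ and $\xi\in\Ext^n(K,K)$.
\end{lemma}

\begin{proof}
We use the spectra $\TR^1=\THH$ and $\TR^2$, together with the restriction and Frobenius maps $\mathsf R,\mathsf F\colon\TR^2\to\TR^1$. They have the following properties.
\begin{itemize}
\item They are functorial for dg functors, and satisfy localization and Zariski descent \cite{BM12}.
\item For a commutative ring $A$, the spectrum $\TR^r(A)$ is connective, and $\pi_0\TR^r(A)$ is the ring $W_r(A)$ of Witt vectors of length $r$. On $\pi_0$, the maps $\mathsf R$ and $\mathsf F$ are the restriction and Frobenius of Witt vectors \cite[Theorem 3.3]{HM97}.
\end{itemize}
Hence, there is a descent spectral sequence with terms $H^i_Z(T,\pi_j\TR^r)$ converging to $\pi_{j-i}\TR^r(\Perf_Z(T))$. Its terms vanish unless $j\geq0$ and $i\leq n$. Therefore,
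\[
\pi_{-n}\TR^r(\Perf_Z(T))=H^n_Z(T,W_r\cO_T),\qquad r=1,2,
\]
and likewise for $W$. Let $\beta$ be the map induced by $\Psi$ for $r=1$.

In characteristic $p$, we have $\mathsf R(a_0,a_1)=a_0$ and $\mathsf F(a_0,a_1)=a_0^p$. Thus, $\mathsf F=\Fr\circ\mathsf R$ on $\pi_{-n}$. Moreover, $\mathsf R$ is surjective there, since $H^n_Z$ is right exact. As $\Psi$ commutes with $\mathsf R$ and $\mathsf F$, it follows that $\beta$ commutes with $\Fr$.

Finally, there is a canonical map $\RHom(K,K)\to\THH(\Perf_Z(T))$, natural for dg functors. It is obtained by taking sections with supports in $Z$ from a map of sheaves $\sHom(K,K)\to\THH$. The truncation $\THH\to\cO_T$ is the map to Hochschild homology relative to $\cO_T$, so the composite $\sHom(K,K)\to\cO_T$ is the trace. Hence, the canonical map sends $\xi$ to $\tr\xi$, and naturality gives the last claim.
\end{proof}

Let $G$ be a family on $T\times W$, and let $x\in T$. Denote by
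\[
\beta_x\colon H^n_x(T,\cO_T)\to H^n_{\Supp G_x}(W,\cO_W)
\]
the map associated to $\Phi_G\colon\Perf_{\{x\}}(T)\to\Perf_{\Supp G_x}(W)$.

\begin{lemma}\label{lem:residue}
There is an $\varepsilon\in\mathbb F_p^\times$, depending only on $n$, such that for all $\tau\in H^0(W,\omega_W)$ and $\eta\in H^n_x(T,\cO_T)$,
\[
\int_T\gamma(G,\tau)\cdot\eta=\varepsilon\int_W\tau\cdot\beta_x(\eta).
\]
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_n$ be the coordinates on $\mathbb A^n$, with dual vector fields $\partial_i$. Put
\[
\xi_0=\partial_1\cdots\partial_n\in\Ext^n(\cO_0,\cO_0),\qquad\eta_0=\tr\xi_0\in H^n_0(\mathbb A^n,\cO),\qquad\varepsilon=\int_{\mathbb A^n}dw_1\wedge\dots\wedge dw_n\cdot\eta_0.
\]
By \eqref{eq:serre}, $\varepsilon\neq0$. It lies in $\mathbb F_p$ because the construction is defined over $\mathbb F_p$. The maximal ideal of the origin kills $\xi_0$, and hence, $\eta_0$. Thus, $\eta_0$ is a nonzero multiple of $[1/(w_1\cdots w_n)]$, and every regular $n$-form $\delta$ on $\mathbb A^n$ satisfies
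\begin{equation}\label{eq:evaluate}
\int_{\mathbb A^n}\delta\cdot\eta_0=\varepsilon\,\delta(\partial_1,\dots,\partial_n)|_0.
\end{equation}

We may assume $T$ is affine and connected. A general linear projection gives a finite morphism $z=(z_1,\dots,z_n)\colon T\to\mathbb A^n$ which is \'etale at $x$ and sends $x$ to $0$. Choose a positive multiple $N$ of $p$ such that each $z_i^N$ kills $\eta$. Put $g_i=z_i^N+z_i^{N+1}$. The polynomial $w^N+w^{N+1}$ has derivative $w^N$, so $g=(g_1,\dots,g_n)\colon T\to\mathbb A^n$ is finite and generically \'etale.

Write $g^*\cO_0=K\oplus K'$, where $K=\cO_{T,x}/(g_1,\dots,g_n)$ and $K'$ is supported away from $x$. The elements of $H^n_x(T,\cO_T)$ killed by all $g_i$ are the multiples of $[1/(g_1\cdots g_n)]$, and $\eta$ is one of them. Hence, there is an $f\in\cO(T)$ which kills $K'$ and satisfies $\eta=f\cdot g^*\eta_0$. Then $\xi=f\cdot g^*\xi_0$ lies in $\Ext^n(K,K)$, and $\tr\xi=\eta$.

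By the projection formula, $\Phi_G\circ g^*=\Phi_{(g\times1)_*G}$. Therefore,
\[
\begin{aligned}
\int_W\tau\cdot\beta_x(\eta)
&=\int_W\tau\cdot\tr\Phi_G(\xi)&&\text{(Lemma~\ref{lem:TR})}\\
&=\gamma\bigl((g\times1)_*G,(g\times1)_*(f\tau)\bigr)(\partial_1,\dots,\partial_n)|_0&&\text{(Definition~\ref{def:gamma})}\\
&=\tr_g\bigl(f\,\gamma(G,\tau)\bigr)(\partial_1,\dots,\partial_n)|_0&&\text{(Lemma~\ref{lem:gamma})}\\
&=\varepsilon^{-1}\int_{\mathbb A^n}\tr_g\bigl(f\,\gamma(G,\tau)\bigr)\cdot\eta_0&&\eqref{eq:evaluate}\\
&=\varepsilon^{-1}\int_T\gamma(G,\tau)\cdot\eta.
\end{aligned}
\]
The last equality is the compatibility of $\int$ with the trace of $g$.
\end{proof}

\begin{proposition}\label{prop:cartier}
For every family $G$ and every $\tau\in H^0(W,\omega_W)$,
\[
C(\gamma(G,\tau))=\gamma(G,C(\tau)).
\]
\end{proposition}

\begin{proof}
Let $x\in T$ and $\eta\in H^n_x(T,\cO_T)$. By \eqref{eq:cartier} and Lemmas~\ref{lem:TR} and~\ref{lem:residue},
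\[
\begin{aligned}
\Bigl(\int_TC(\gamma(G,\tau))\cdot\eta\Bigr)^p
&=\int_T\gamma(G,\tau)\cdot\Fr(\eta)
=\varepsilon\int_W\tau\cdot\Fr(\beta_x(\eta))\\
&=\Bigl(\varepsilon\int_WC(\tau)\cdot\beta_x(\eta)\Bigr)^p
=\Bigl(\int_T\gamma(G,C(\tau))\cdot\eta\Bigr)^p.
\end{aligned}
\]
Here we used $\varepsilon^p=\varepsilon$. By local duality, the germ of an $n$-form at $x$ is determined by its pairing with $H^n_x(T,\cO_T)$. The claim follows.
\end{proof}

\section{Invariants}\label{sec:invariants}

Let $X$ and $Y$ be normal Fourier--Mukai partners. We use the isomorphism $\rho\colon R(X)\to R(Y)$ fixed after Lemma~\ref{lem:normalize}.

\begin{theorem}\label{thm:transfer}
Assume $\operatorname{char}k=0$. Let $s\in R(X)_m$ with $m\neq0$. If $\rho(s)$ is logarithmic (resp.\ integrable), then so is $s$.
\end{theorem}

\begin{proof}
We may assume $s\neq0$, and we use the notation of Proposition~\ref{prop:identity}. By Lemma~\ref{lem:log}(1), the root $\tau$ of $\rho(s)$ is logarithmic. By Proposition~\ref{prop:poles}, so is each $\gamma(G_\zeta,\tau)$. Hence, Proposition~\ref{prop:identity} and Lemma~\ref{lem:log}(2) show that $\sigma$ is logarithmic. Applying Lemma~\ref{lem:log}(1) once more, $s=\sigma^m$ is logarithmic. The integrable case is identical.
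\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:log}(3), for $m\geq1$ the space $\overline R(X_\reg)_m$ is the set of logarithmic elements of $R(X)_m$, and similarly for $Y$. In degree zero, both logarithmic canonical rings are $k$. Hence, by Theorem~\ref{thm:transfer}, $\rho^{-1}$ restricts to an injective homomorphism of graded $k$-algebras
\[
\overline R(Y_\reg)\to\overline R(X_\reg).
\]
Exchanging $X$ and $Y$ gives a graded injection in the other direction. Since the graded pieces are finite dimensional, both maps are bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cy}]
We prove (1). By Lemma~\ref{lem:log}(3), the geometric genus of a smooth projective model of $X$ is the dimension of the space of integrable elements of $R(X)_1$. By Theorem~\ref{thm:transfer}, the corresponding space for $Y$ injects into it. Symmetry gives equality.

We prove (2). The effective $\mathbb Q$-divisors $\Delta$ with $K_X+\Delta\sim_{\mathbb Q}0$ are the divisors $\operatorname{div}(s)/m$, where $m\geq1$ and $0\neq s\in R(X)_{-m}$. By Lemma~\ref{lem:log}(4), $X$ is of Calabi--Yau type (resp.\ klt Calabi--Yau type) exactly when $R(X)$ has a nonzero logarithmic (resp.\ integrable) homogeneous element of negative degree. By Theorem~\ref{thm:transfer}, this property passes from $Y$ to $X$, and the converse follows by symmetry.

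Finally, $X$ is of Fano type if, and only if, it is of klt Calabi--Yau type and $-K_X$ is big \cite[\S2.10]{Bir19}. Bigness of $-K_X$ depends only on $n$ and on the dimensions of the spaces $R(X)_{-m}$. These agree for $X$ and $Y$ by Lemma~\ref{lem:gorenstein} and Proposition~\ref{prop:ring}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fsplit}]
Since $X$ is normal, duality for $\Fr$ on the Gorenstein locus identifies $R(X)_{1-p}$ with $\Hom(\Fr_*\cO_X,\cO_X)$. The homomorphism $\psi_s$ corresponding to $s$ is characterized by
\[
\psi_s(f)\,\sigma=C(f\,s\,\sigma^p)
\]
for any \'etale local generator $\sigma$ of $\omega_U$. If $\sigma^{1-p}=s$, this gives $\psi_s(1)\,\sigma=C(\sigma)$. Hence, for $s\neq0$, the map $\psi_s$ is a splitting if, and only if, the tautological root of $s$ is fixed by $C$. This may be checked over any nonempty open subset of $U$, because $\psi_s(1)$ is a regular function on $X$. The same holds for $Y$.

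Suppose $t\in R(Y)_{1-p}$ is a splitting, and put $s=\rho^{-1}(t)$. Apply Proposition~\ref{prop:identity} with $m=1-p$. The roots of unity in question are the elements of $\mathbb F_p^\times$, so
\[
-\sigma=\sum_{\zeta\in\mathbb F_p^\times}\zeta\,\gamma(G_\zeta,\tau).
\]
We have $C(\tau)=\tau$. By Proposition~\ref{prop:cartier}, each $\gamma(G_\zeta,\tau)$ is fixed by $C$. Since $C$ is $\mathbb F_p$-linear, $C(\sigma)=\sigma$. Thus, $s$ is a splitting of $X$. The converse follows by symmetry.
\end{proof}

\begin{remark}\label{rmk:limit}
A form $s$ of weight $m\geq2$ is regular on a smooth projective model exactly when $A_s(D)\geq1$ for all $D$. Unlike the conditions $A_s\geq0$ and $A_s>0$, this condition does not descend along ramified covers. Consequently, our argument does not compare the higher plurigenera of smooth projective models in general. It does so for projective partners with canonical singularities, where these plurigenera are the dimensions of the spaces $R(X)_m$.
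\end{remark}

\end{document}
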